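\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\e}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ip}[2]{(#1\mid #2)}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Drift and blow-up near harmonic maps]
{Arbitrary drift and finite-time blow-up near every harmonic map
for the heat-flow and Landau--Lifshitz equations on $\R^2$}
\author{Claude}
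\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the damped Landau--Lifshitz equations, including the harmonic map heat-flow, for maps from $\R^2$ to $\Sp^2$ with nearly minimal energy and no symmetry. Equivariant harmonic maps of degree $m\ge3$ are known to be asymptotically stable in their symmetry class. Without symmetry, stability in the energy space fails completely. First, every continuous path in the $4m$-dimensional space of harmonic maps of degree $m$ is followed, after a change of time and with any prescribed accuracy, by a global smooth solution. In particular a single solution can accumulate at all of these maps. Second, every harmonic map of degree $m\ge2$ is a limit, uniformly and in energy, of smooth data which blow up in finite time. The proofs show that spatial infinity drives a solution along a distribution of complex rank three on the space of rational maps, and that this distribution is controllable in every degree.
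\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Results}

We consider the Landau--Lifshitz equation with damping,
\begin{equation}\label{LL}
u_t=a_1(\Delta u+|\nabla u|^2u)+a_2\,u\times\Delta u,\qquad a_1>0,\quad a_2\in\R,
\end{equation}
for maps $u:[0,T)\times\R^2\to\Sp^2\subset\R^3$. When $a_2=0$ this is the harmonic map heat-flow. Let $i$ act on $T_u\Sp^2$ as $u\times$, and define the \emph{defect}
\[
\psi=\db u:=\tfrac12(\p_1u+i\p_2u).
\]
The energy, which decreases along \eqref{LL}, is
\begin{equation}\label{bog}
\E(u)=\tfrac12\|\nabla u\|_{2}^2=4\pi\deg u+2\|\psi\|_2^2 .
\end{equation}
Its minimizers in degree $m\ge1$ form the complex manifold $\M_m$ of rational functions of degree $m$ in $z=x_1+ix_2$. Up to reflection, these are all the nonconstant harmonic maps of finite energy. We fix a point $k\in\Sp^2$ and put
\[
\HH_m=\{f\in\M_m: f(\infty)=k\},\qquad
\|u-f\|_X=\|u-f\|_\infty+\|\nabla(u-f)\|_2 .
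\]
The manifold $\HH_m$ is connected and has real dimension $4m$. The basic questions about a solution starting near $\HH_m$ are whether it stays smooth, and where it goes.

Under $m$-equivariant symmetry, only a scale and an angle remain of the $4m$ parameters. Following \cite{GKT,GGT}, Gustafson, Nakanishi and Tsai \cite{GNT} proved that for $m\ge3$ every equivariant solution of nearly minimal energy is global and converges to one harmonic map. For the corotational heat-flow with $m=2$ they found that such solutions are still global, but that the tail of the data can make the scale tend to $0$, tend to $\infty$, or oscillate forever. See \cite{WZZ2} for the effect of tails when $m=1$, and \cite{KM,JK,Sa} for large corotational data with $m\ge2$. For $m=1$, blow-up in finite time does occur \cite{CDY}, even arbitrarily close to the harmonic map \cite{RS,XZ}.

Much less is known without symmetry. Singular solutions are constructed in \cite{DPW,WZZ1}, from data which already contain highly concentrated bubbles of degree one. D\'avila and Van Steirteghem \cite{DV} proved that the degree one harmonic map is asymptotically stable for the heat-flow under sufficiently decaying perturbations. Jendrej, Lawrie and Schlag \cite{JLS} showed that the heat-flow approaches the family of multi-bubble configurations, leaving open whether the configuration depends on the sequence of times. When the domain is $\Sp^2$, Topping \cite{To} proved that heat-flows of nearly minimal energy converge.

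Our first result says that on $\R^2$ there is no restriction at all on the motion along the harmonic maps.

\begin{thm}\label{thm1}
Let $m\ge1$. Let $s\mapsto f_s$ be any continuous path $[0,\infty)\to\HH_m$, and let $\e:[0,\infty)\to(0,\infty)$ be any continuous function. Then there are a global smooth finite-energy solution $u$ of \eqref{LL} and an increasing homeomorphism $t\mapsto s(t)$ of $[0,\infty)$ such that
\[
\|u(t)-f_{s(t)}\|_X<\e(s(t))\qquad\text{for all }t\ge0 .
\]
\end{thm}

Thus each of the following occurs for data arbitrarily $X$-close to any given $f\in\HH_m$.
\begin{enumerate}
\item The solution converges to any other prescribed map in $\HH_m$.
\item The solution accumulates, in $X$ and without rescaling, at every map in $\HH_m$.
\item Every bubble tree which is a limit of maps in $\HH_m$ appears along some sequence $t_n\to\infty$, for one and the same solution.
\end{enumerate}
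For (2) and (3), take a path all of whose tails are dense, and let $\e(s)\to0$. In particular the number, the degrees and the shapes of the bubbles in \cite{JLS} can all depend on the sequence of times.

The second result shows that regularity is lost as well.

\begin{thm}\label{thm2}
Let $m\ge2$, $f\in\HH_m$ and $\e>0$. Then there is a smooth map $u_0$ with $\|u_0-f\|_X<\e$ whose solution of \eqref{LL} blows up in finite time.
\end{thm}

This applies to the equivariant maps $z^m$, which by \cite{GNT} are asymptotically stable in their symmetry class for $m\ge3$. Note that $f$ is fixed while $\e\to0$, so no concentration is present in the data. Our proofs use the damping throughout, and we make no claim about the Schr\"odinger case $a_1=0$.

\subsection{The main difficulty and the main idea}
As in the case $m=2$ of \cite{GNT}, we place small perturbations at larger and larger distances, so that they act one after another. A perturbation of size $\theta$ costs energy $O(\theta^2)$ and can move the harmonic map by about $\theta$. Hence long distances can be covered with little energy.

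The difficulty is that very few directions respond. A Jacobi field decaying like $|x|^{-3}$ does not feel a distant perturbation, which is the reason for the stability in \cite{GNT}. The solution can therefore move only along the orthogonal complement $\D$ of these fields. This distribution has complex rank $3$, while $\M_m$ has complex dimension $2m+1$.

The main point is that $\D$ is not integrable. A closed cycle of perturbations changes the shape of the map, and we prove that all shapes can be approached in this way. We compute the brackets of $\D$ near a configuration of small separated bubbles. To make the conclusion global, we inflate one bubble by a volume-preserving flow. The remaining $m-1$ bubbles then form a small cluster which can be steered by the large one, and this allows an induction on $m$.

For Theorem \ref{thm2} we first steer the solution until one bubble is small. Its size and angle form a complex number $b$, which cannot vanish while the solution is smooth. We then find a disc of further perturbations on whose boundary $b$ eventually winds around $0$. The view of blow-up as a topological event in a family of solutions comes from van den Berg and Williams \cite{BW}.

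\subsection{Organization of the paper}
Section \ref{defect} contains the estimates for the defect. Section \ref{dist} defines $\D$ and states its controllability. The perturbations are introduced in Section \ref{pert}, and their effect is computed in Section \ref{evol}, where Theorem \ref{thm1} is proved. Theorem \ref{thm2} is proved in Section \ref{bubble}. The proofs of controllability and of a local decay estimate are postponed to Sections \ref{control} and \ref{pfdecay}.

\subsection{Some further notation}
We write $\jx=(1+|x|^2)^{1/2}$ and $B_r=\{|x|<r\}$. We fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ on $B_1$ and to $0$ outside $B_2$. Integrals which do not converge absolutely are principal values over discs.

A \emph{coordinate centred at} $p\in\Sp^2$ is a holomorphic stereographic coordinate $w$ with $w(p)=0$, so that the metric is $4|dw|^2/(1+|w|^2)^2$. We also write $w$ for the coordinate of the solution, and $f$ for that of a harmonic map $f$. Let $P_u$ be the projection onto $T_u\Sp^2$, let $D_\mu=P_u\p_\mu$, and put $D=\frac12(D_1-iD_2)$, $\bar D=\frac12(D_1+iD_2)$. In the frame $\p_w$,
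\[
D_\mu=\p_\mu+\Gamma\,\p_\mu w,\qquad \Gamma=-2\bar w/(1+|w|^2).
\]
With $a=a_1+ia_2$, and after rescaling time by $4$, \eqref{LL} becomes $u_t=aD\psi$.

Smooth solutions have $\nabla u\in H^j$ for all $j$. We use the standard local theory \cite{St,GH,Ha}. Such solutions exist locally and are unique. On compact time intervals they depend continuously on the data and on smooth lower order perturbations of the equation. They can be continued unless a fixed quantum of energy concentrates in arbitrarily small discs. Finally, integration by parts gives, for $f\in\M_m$,
\begin{equation}\label{H1}
\|\nabla(u-f)\|_2^2=2\E(u)-2\E(f)+\int|\nabla f|^2|u-f|^2 .
\end{equation}
So closeness in $X$ follows from the smallness of $\|u-f\|_\infty$ and $\|\psi\|_2$.

\section{Estimates for the defect}\label{defect}
We allow a tangent forcing term $\F$, and consider maps $U$ with
\begin{equation}\label{forced}
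U_t=aD\psi+\F,\qquad \psi=\db U,\qquad D_t\psi=\bar D(aD\psi+\F).
\end{equation}
The adjoint of $D$ is $-\bar D$. For a tangent field $\phi$ along $U$, put $\tn\phi=\||\nabla\phi|+|\nabla U||\phi|\|_2$. Integration by parts gives
\begin{equation}\label{boch}
4\|D\phi\|_2^2=\int|D_1\phi|^2+|D_2\phi|^2+\big(\tfrac12|\nabla U|^2-2|\psi|^2\big)|\phi|^2 .
\end{equation}
For $2\le q\le3$, the embedding $W^{1,1}\subset L^2$ gives
$\int|\psi|^{q+2}\lec\|\psi\|_2^2\|\nabla|\psi|^{q/2}\|_2^2$. Hence there is a small $\delta_*>0$ such that, if $\|\psi\|_2\le2\delta_*$, then $\tn\phi\lec\|D\phi\|_2$ for $\phi=|\psi|^{q/2-1}\psi$. Coercivity of this kind goes back to \cite{To}; see also \cite{SW}. For $q=2$ we obtain, with some $c_0>0$,
\begin{equation}\label{en}
\tfrac{d}{dt}\|\psi\|_2^2+c_0\tn\psi^2\lec\|\F\|_2^2 .
\end{equation}

\begin{lem}\label{Lq}
There is $q=q(a)\in(2,3)$ such that, with $\alpha=1-2/q$, every smooth solution with $\F=0$ and $\|\psi(0)\|_2\le2\delta_*$ satisfies
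\begin{equation}\label{Lqest}
\int\|\psi\|_4^4\,dt\lec1,\qquad \|\psi(t)\|_q\lec t^{-\alpha/2}.
\end{equation}
\end{lem}

\begin{proof}
The first bound follows from \eqref{en}. With $\phi=|\psi|^{q/2-1}\psi$ we have
\[
\tfrac1q\tfrac d{dt}\|\psi\|_q^q=-\int aD\psi\cdot D(|\psi|^{q-2}\psi)
\le-a_1\|D\phi\|_2^2+C\alpha\tn\phi^2\le0
\]
if $\alpha$ is small. By \eqref{en}, $\|\nabla\psi(t')\|_2^2\lec1/t$ for some $t'<t$. Now use $\|\psi\|_q\lec\|\psi\|_2^{1-\alpha}\|\nabla\psi\|_2^\alpha$ at time $t'$.
\end{proof}

Suppose that $U$ has bounded energy and is uniformly close, on some disc, to a fixed nonconstant smooth map. Then $|\nabla U|$ is bounded below on a subset of that disc of definite measure. The Poincar\'e and Hardy inequalities then give
\begin{equation}\label{hardy}
\|\jx^{-1-\nu}\phi\|_2\le C_\nu\tn\phi\qquad(\nu>0).
\end{equation}
We measure the local size of the defect by
\[
n(t)=\|\jx^{-3/2}\psi\|_2+\big\|\jx^{-1/2}(|\nabla\psi|+|\nabla U||\psi|)\big\|_2 .
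\]
The next estimate gains a full logarithm over \eqref{en}, because the harmonic map acts on $\psi$ like an absorbing obstacle.

\begin{lem}\label{decay}
Let $T$ be large and $2T\le T_1\le4T$. Let $U$ solve \eqref{forced} on $[T,T_1]$ with bounded energy, $\|\psi\|_2\le2\delta_*$ and $\int(\|\psi\|_4^4+\|\F\|_2^2)dt\lec1$. Assume \eqref{hardy}. Assume also that for some coordinate $w$ and some fixed $r_0\ge2$,
\[
|w|\le1,\qquad |w|\lec|x|^{-1}+T^{-\alpha/4}\qquad(|x|\ge r_0).
\]
Then
\[
\int_{2T}^{T_1}n^2dt\lec\frac1{T\log^2T}\int_T^{2T}\|\psi\|_2^2dt+\int_T^{T_1}\|\F\|_2^2dt .
\]
\end{lem}
The proof is in Section \ref{pfdecay}.

\section{The directions of drift}\label{dist}
The space $T_f\M_m$ consists of the holomorphic sections of $f^*T\Sp^2$ over $\C\cup\{\infty\}$. Let $V_j=V_j(f)$ be the subspace of sections which are $O(|z|^{-j})$ at infinity. It has codimension $j$ for $j=1,2,3$. In a coordinate centred at $f(\infty)$ we write
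\[
f=\frac{\beta_1}z+\frac{\beta_2}{z^2}+\cdots,\qquad
\eta=\eta_0+\frac{\eta_1}z+\frac{\eta_2}{z^2}+\cdots,\qquad
\ip\zeta\eta=\int\frac{\zeta\bar\eta\,dx}{(1+|f|^2)^2}.
\]
Thus $\int\zeta\cdot\eta=4\Re\ip\zeta\eta$ for the corresponding vectors in $\R^3$. Define
\[
\D_f=\{\zeta\in T_f\M_m:\ip\zeta\eta=0\text{ for all }\eta\in V_3\}.
\]
These integrals converge absolutely. The distribution $\D$ is real-analytic and has complex rank $3$. It is invariant under the connected group $G$ generated by the rotations of $\Sp^2$ and the complex affine maps of $\C$. We call its elements \emph{horizontal}. Two of them, $X_1\in V_1$ and $X_2\in V_2$, are defined by
\begin{equation}\label{X}
d\beta_1(X_1)=1,\qquad \ip{X_1}\eta=0,\qquad \ip{X_2}\eta=\bar\eta_2\qquad(\eta\in V_2).
\end{equation}
Let $O_m\subset\M_m$ be the open set where the real sections of $\D$ and their iterated Lie brackets span the tangent space.

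\begin{thm}\label{ctrl}
For every $m\ge1$, the set $O_m$ is connected and dense, and $\HH_m\setminus O_m$ is a real-analytic subset of $\HH_m$ of real codimension at least two.
\end{thm}
This will be proved in Section \ref{control}.

\section{Perturbations at spatial infinity}\label{pert}
We say that a global smooth solution $u$ \emph{settles at} $f\in\M_m$ if
\[
\|u(t)-f\|_2+\|u(t)-f\|_\infty+\sqrt t\,\|\psi(t)\|_2\to0\qquad(t\to\infty).
\]
We will replace $u(0,x)$ by $\RR(0,x)u(0,x)$, where $\RR(t,x)\in SO(3)$, and $\RR(0,x)$ is the identity for $|x|\le R$. Fix a coordinate $w$ centred at $p=f(\infty)$. Let $\operatorname{Rot}(w)$ be the shortest rotation taking $p$ to the point with coordinate $w$. There are three types of $\RR$, each depending on $0<\theta\ll1$, on $R\gg1$, and on $c\in\C$ with $|c|\le1$.

\smallskip\noindent\emph{Type 1.} We take the time-independent field
\[
\RR=\operatorname{Rot}\big(\theta c(1-\chi(x/R))/z\big),
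\]
and put $\zeta=cX_1$.

\smallskip\noindent\emph{Types 0 and 2.} Let $w_0=c(1-\chi)$ for type $0$, and $w_0=c\chi(1-\chi)\bar z^2$ for type $2$. Suppose first that $R=1$. Let $v$ be the solution of \eqref{LL}, written in the coordinate $w$, with data $\theta w_0$. It is even in $x$, and solves $v_t=a(\p\db v+\Gamma\,\p v\,\db v)$. The usual small data contraction gives, with $\sigma=\sqrt{1+t}$,
\[
|\p_t^l\nabla^j(v-\theta w_0(\infty))|\lec\theta\sigma^{-2-2l-j}\langle x/\sigma\rangle^{-10}.
\]
The difference from the linear solution obeys the same bounds with an extra factor $\theta$.

Write $\operatorname{Rot}(v)^{-1}\p_\mu\operatorname{Rot}(v)=\Omega^0_\mu\times$ and $A_\mu=\Omega^0_\mu\cdot p=O(\theta^2)$. At $x=0$ we have $\nabla v=0$. Hence $\Omega^0_j=0$ there, and by the Maurer--Cartan equation $\p_jA_l$ is symmetric there. We set $\RR=\operatorname{Rot}(v)\exp(\vartheta\,p\times)$, where
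\[
\vartheta=\chi(x/\sigma)\Big[\int_t^\infty A_t(t',0)dt'-\tfrac12\p_jA_l(t,0)x_jx_l\Big]-\int_0^\infty A_t(t',0)dt' .
\]
For general $R$ we replace $(t,x)$ by $(t/R^2,x/R)$.

Now put $\sigma=\sqrt{R^2+t}$, $y=x/\sigma$, $\theta_t=\theta R^2/\sigma^2$, and $\RR^{-1}\p_\mu\RR=\Omega_\mu\times$. For a constant rotation $\RR_\infty$ we have
\begin{equation}\label{Rest}
\begin{gathered}
|\p_t^l\nabla^j(\RR-\RR_\infty)|\lec\theta_t\sigma^{-2l-j}\langle y\rangle^{-10},\\
\Omega_j=0,\quad\nabla(\Omega_j\cdot p)=0,\quad\Omega_t\cdot p=0\quad\text{at }x=0 .
\end{gathered}
\end{equation}
Also $\RR=I+\theta\varrho(t,x)\times+O(\theta^2)$, and the remainder minus its limit obeys the first line of \eqref{Rest} with an extra factor $\theta$. Let $\varrho_\infty$ be the limit of $\varrho$. We define $\zeta\in\D_f$ by
\begin{equation}\label{zeta}
\zeta-\varrho_\infty\times f\in V_2,\qquad
\ip\zeta\eta=\bar\eta_2\int w_0\,\bar z^{-2}dx\quad(\eta\in V_2).
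\end{equation}
For type $0$ we have $\zeta(\infty)=c$. For type $2$, $\zeta$ is a positive multiple of $cX_2$. So the three types, with $c=1$ and $c=i$, give a smooth local real frame of $\D$.

\begin{lem}\label{step}
Let $f$ range over a compact subset of $\M_m$, and let $\theta$ be small. Suppose that $u$ settles at $f$ and that $\|\psi(0)\|_2\le\delta_*$. If $T_0$ is large enough, and then $R$ is large enough, the solution $\tilde u$ with data $\RR(0)u(0)$ is global and settles at a map
\[
\tilde f=f+\theta\zeta+O(\theta^2).
\]
Moreover $\|\tilde u(t)-f\|_\infty\lec\theta$ for $t\ge T_0$, and $\RR^{-1}\tilde u-u\to0$ in $C([0,2T_0];H^j)$ for all $j$ as $R\to\infty$. The implicit constants and the smallness of $\theta$ depend only on $a$ and the compact set.
\end{lem}

To prepare for the proof, note that $U=\RR^{-1}\tilde u$ solves \eqref{forced} with
\[
\F[U]=\tfrac a2(\Omega_j\cdot U)\,i\p_jU
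+\tfrac a4P_U\big[\p_j\Omega_j\times U+\Omega_j\times(\Omega_j\times U)\big]-\Omega_t\times U .
\]
This forcing is $O(1/R)$ in Sobolev norms, which proves the convergence on $[0,2T_0]$.

For types $0$ and $2$ we need more. Since $\RR p$ is the solution $v$, we have $\F[p]=0$. The covariant derivative at $p$ of the vector field $U\mapsto\Omega\times U$ is $i\,\Omega\cdot p$. So \eqref{Rest} gives
\[
|\F[f]|\lec\theta_t\sigma^{-2}\big(|y|\langle y\rangle^{-2}+\jx^{-1}\big)\jx^{-1}.
\]
The correction $\vartheta$ was introduced to produce the factor $|y|$, without which the $L^2$ norm would lose a logarithm. If $\|U-f\|_\infty$ is small, then
\[
\|\min(\jx,\sigma)\nabla(U-f)\|_2\lec\|U-f\|_2+\sigma\|\psi\|_2 .
\]
This follows from $\|\nabla h\|_2=2\|\db h\|_2$, applied in finitely many coordinates to the weighted difference of the two maps. Therefore
\begin{equation}\label{Fest}
\|\F[f]\|_2\lec\theta_t\sigma^{-2},\qquad
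\|\F[U]-\F[f]\|_2\lec\theta_t\sigma^{-2}\big(\|U-f\|_2+\sigma\|\psi\|_2\big).
\end{equation}

\section{Decay estimates and parameter evolution}\label{evol}
We now prove Lemma \ref{step}. For types $0$ and $2$, let $U=\RR^{-1}\tilde u$ and take the reference map $F=f$.

For type $1$, let $U=\tilde u$, so that $\F=0$. For $t\le R^2$ take $F=\RR f$, so that $\|\db F\|_2\lec\theta/R$. For $t>R^2$ take a fixed $F\in\M_m$ within $O(\theta)$ of $f$, with $F(\infty)=p$ and $\beta_1(F)=\beta_1(f)+\theta c$. The two choices differ by $O(\theta\sqrt{\log R})$ in $L^2$.

In all cases $\psi=\db U$ satisfies $\|\psi\|_2\le2\delta_*$ and \eqref{Lqest}, by Lemma \ref{Lq} and \eqref{Rest}. By the choice of $T_0$ and $R$ we may assume that
\begin{equation}\label{init}
\|U-F\|_2+\|U-f\|_\infty+\sqrt t\,\|\psi\|_2+t^{-\alpha/4}\le\theta^2\qquad(T_0\le t\le2T_0).
\end{equation}

\subsection{Two differential inequalities}
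For any $\R^3$-valued function $H$,
\[
\bar D(P_UH)=\tfrac12(P_U\p_1H+iP_U\p_2H)-(U\cdot H)\psi .
\]
The antilinear part of $P_U:T_F\Sp^2\to T_U\Sp^2$ has norm $|U-F|^2/4$, and $|\nabla F|\lec\jx^{-2}$. Taking $H=F$ and integrating by parts, we get
\begin{equation}\label{L2}
\tfrac12\tfrac d{dt}\|U-F\|_2^2+a_1\!\int(U\cdot F)|\psi|^2
\lec(n+\|\F\|_2)\|U-F\|_2+\|\db F\|_2\|\psi\|_2 .
\end{equation}
For $H=\eta\in V_2(f)$, the expression in parentheses and $U\cdot H$ both vanish when $U=f$. Hence
\begin{equation}\label{mom}
\Big|\frac d{dt}\int(U-f)\cdot\eta-\int\F\cdot\eta\Big|
\lec\int|U-f||\psi|\big(\jx^{-3}+\jx^{-2}|\psi|\big).
\end{equation}
The right side is $\lec n\|U-f\|_\infty$.

\subsection{A priori bounds}
Define
\begin{align*}
A(t)&=\sup_{[T_0,t]}\|U-F\|_2+\Big(\int_{T_0}^t\|\psi\|_2^2\Big)^{1/2},\\
S(t)&=\sum_{T=2^jT_0\le t}\Big(T\int_T^{\min(2T,t)}\big(n^2+\|\F\|_2^2\big)\Big)^{1/2},
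\end{align*}
where $j\ge0$. Then $\int_{T_0}^t(n+\|\F\|_2)\lec S(t)$. We argue by continuity, assuming that $\|U-f\|_\infty\le\delta$ for a small fixed $\delta$, and that $A(t)\le\sqrt{\log t}$.

Choose $r_0$ so that $|f|\le1/10$ outside $B_{r_0}$, and put $d=\|U-f\|_{L^2(B_{4r_0})}$. We claim that
\begin{equation}\label{pt}
|U-f|\lec d\,\jx^{-1}+t^{-\alpha/4}.
\end{equation}
Indeed, on a region of diameter $\lec t^{1/4}$ where both maps have bounded coordinates, their difference is a holomorphic function plus a Cauchy transform of size $t^{\alpha/4}\|\psi\|_q\lec t^{-\alpha/4}$. The mean value inequality gives \eqref{pt} in $B_{3r_0}$. It also gives \eqref{pt} for $|x|\ge t^{1/4}$, since the $L^2$ norm of $U-f$ on discs of radius $t^{1/4}$ is $O(\sqrt{\log t})$. On the annulus in between, use the Laurent decomposition of the holomorphic part.

Lemma \ref{decay} now applies on each dyadic time interval. We sum it using the Cauchy--Schwarz inequality, and use \eqref{en}, \eqref{Fest} and \eqref{init}. Together with \eqref{L2}, this gives
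\[
S\lec\theta(1+A)+A/\sqrt{\log T_0},\qquad A\lec\theta+S,
\]
for types $0$ and $2$, and for type $1$ when $t\le R^2$. In these cases $A+S\lec\theta$. For type $1$ and $t>R^2$, the remaining dyadic times are $\gtrsim R^2$, so
\[
S\lec\theta+A/\sqrt{\log R},\qquad A\lec\theta\sqrt{\log R}+S .
\]
Thus in every case
\begin{equation}\label{apriori}
S\lec\theta,\qquad A(t)\lec\theta\sqrt{\log\min(t,R^2)},\qquad d\lec\theta^2+S\lec\theta .
\end{equation}
By \eqref{pt} this improves our assumptions, and $\|U-f\|_\infty\lec\theta$. By \eqref{H1} no energy concentrates, so the solution is global.

\subsection{Convergence}
Since $S(\infty)<\infty$, $U$ converges in $L^2(B_{4r_0})$. Every local limit of $U$ is holomorphic. Hence $U$ converges locally uniformly to some $f'\in\M_m$ with $f'-F\in L^2$. Since $\int^\infty\|\psi\|_2^2dt<\infty$, \eqref{en} and Lemma \ref{decay} give
\[
\sqrt t\,\|\psi\|_2\to0,\qquad
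d'(t):=\|U-f'\|_{L^2(B_{4r_0})}=o\big((\log t)^{-1/2}\big).
\]
Put $h=(1-\chi(x/r_0))(w-f')$, and let $\Pi$ be the Fourier projection onto frequencies below $1/(M\sqrt t)$, with $M$ fixed. The formula for $\db h$ gives
\[
\|(1-\Pi)h(t)\|_2\lec M\sqrt t\,\|\psi\|_2+d'(t)\sqrt{\log(M^2t)}\to0 .
\]
On the other hand $h_t=a\p[(1-\chi(x/r_0))\db w]+e$, where by \eqref{pt}
\[
\|e\|_2\lec n+\|\F\|_2+t^{-\alpha/4}\tn\psi .
\]
This is integrable in time, because $\int_T^{2T}\tn\psi^2dt=O(1/T)$. So for fixed $t_0$,
\[
\limsup_{t\to\infty}\|\Pi h(t)\|_2\lec A(\infty)/M+\int_{t_0}^\infty\|e\|_2\,dt .
\]
Letting $M,t_0\to\infty$, we see that $U\to f'$ in $L^2$. The convergence is also uniform, by the argument for \eqref{pt}. Hence $\tilde u$ settles at $\tilde f=f'$ for type $1$, and by \eqref{Rest} at $\tilde f=\RR_\infty f'$ for types $0$ and $2$.

\subsection{The displacement}
Integrating \eqref{mom}, we obtain for $\eta\in V_2$
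\[
\int(f'-f)\cdot\eta=\int_{T_0}^\infty\!\!\int\F\cdot\eta\,dx\,dt+O(\theta^2).
\]
For type $1$ we have $\F=0$ and $\beta_1(f')=\beta_1(f)+\theta c$. Thus $f'=f+\theta cX_1+O(\theta^2)$.

For types $0$ and $2$, \eqref{Fest} and $A\lec\theta$ allow us to replace $\F[U]$ by
\[
\F[f]=-\theta(\p_t-aD\bar D)(\varrho\times f)+O\big(\theta\,\theta_t\sigma^{-2}\jx^{-1}\big),
\]
where $D,\bar D$ are taken along $f$. The term with $D\bar D$ drops out because $\bar D\eta=0$. Therefore
\[
\int(f'-f)\cdot\eta=\theta\int\big((\varrho(T_0)-\varrho_\infty)\times f\big)\cdot\eta+O(\theta^2).
\]
As $R\to\infty$, $\ip{\varrho(T_0)\times f}\eta\to\bar\eta_2\int w_0\bar z^{-2}$ by scaling. Since $f'-f\in L^2$, comparison with \eqref{zeta} gives $\RR_\infty f'=f+\theta\zeta+O(\theta^2)$. This proves Lemma \ref{step}.

\medskip\noindent{\bf Completion of the proof of Theorem \ref{thm1}:}
By Theorem \ref{ctrl} and general position, we may assume that the path lies in $O_m$. Choose a fine partition $0=s_0<s_1<\cdots\to\infty$, and small connected neighbourhoods $W_l\Subset O_m$ of $\{f_s:s_l\le s\le s_{l+1}\}$. We start with the static solution $f_0$.

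Suppose we have a solution which settles in $W_l$. By the Chow--Rashevskii theorem \cite{Mo}, its limit can be joined within $W_l$ to a point of $W_l\cap W_{l+1}$ by finitely many integral curves of the fields $\pm\zeta$. Lemma \ref{step} performs one step of Euler's method for these fields. So $O_l(1/\theta)$ steps of size $\theta$ produce a solution which settles in $W_{l+1}$, with all intermediate limits in $W_l$. We call this stage $l$, and make at least one step in each stage.

We obtain solutions $u^j$ settling at maps $f^j$, where $u^{j+1}$ comes from $u^j$ with parameters $\theta_j$, $T_j\uparrow\infty$ and $R_j$. We take $T_j$ so large that $\|\db u^j(T_j)\|_2\le\theta_j$. If $R_j$ is large, then for $t\le T_j$:
\begin{enumerate}
\item $|u^{j+1}-u^j|$ is as small as we like for $|x|\le R_j$, and $|u^{j+1}-f^j(\infty)|\le C_l\theta_j$ elsewhere;
\item $\|\db u^{j+1}\|_2^2\le\|\db u^j\|_2^2+C_l\theta_j^2$;
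\item the $L^2$ norms of the derivatives of orders $2,\dots,j$ increase by at most $2^{-j}$.
\end{enumerate}
The sum of $C_l\theta_j^2$ over stage $l$ is $O_l(\theta)$, so it can be made arbitrarily small. In particular we can keep $\|\db u^j(0)\|_2\le\delta_*$. Also $f^j(\infty)$ is as close to $k$ as we like, by the choice of $W_l$.

Hence $u^j$ converges locally smoothly to a global smooth solution $u$. On $[T_j,T_{j+1}]$ we have $\|u^{j+1}-f^j\|_\infty\le C_l\theta_j$. By (1) and (2), the later steps keep $\|u-f^j\|_\infty+\|\db u\|_2$ below any bound assigned in advance to the stage. The same holds on the initial interval $[0,T_0]$, with $j=0$. Let $s(t)$ run through $[s_l,s_{l+1}]$ during stage $l$, and use \eqref{H1}. \qed

\smallskip
Stopping after finitely many stages, we also obtain the following.
\begin{equation}\label{finite}
\parbox{0.85\textwidth}{Arbitrarily $X$-close to any map in $\HH_m$ there are data whose solutions settle arbitrarily close to any other map in $\HH_m$.}
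\end{equation}

\section{Special estimates near a small bubble}\label{bubble}
Let $m\ge2$. In this section $f$ denotes a map in $\HH_{m-1}$, and $X_1=X_1(f)$. The function $z_0\mapsto\ip{X_1}{X_1/(z-z_0)}$ is the conjugate Cauchy transform of a nonzero density, so it is not identically zero. After a translation we may assume that it is nonzero at $z_0=0$, that $X_1(0)\ne0$, and that $0$ is not a pole of $f$.

Near the origin we use a coordinate $w$ centred at $f(0)$, and we fix a disc $B_*$ about $0$ such that $|f|\le1/10$ on $2B_*$. A multiple $\eta$ of $X_1/z$ satisfies
\[
\eta=(z^{-1}+O(1))\p_w\ \text{ near }0,\qquad
\eta=O(|z|^{-2})\ \text{ at }\infty,\qquad \kappa:=\ip{X_1}\eta\ne0 .
\]
We choose $r$ small, then $\theta$ small, then $\lambda_0$ small, and then $T_0$ and $R$ large. The symbol $o(1)$ refers to $\theta\to0$ with $r$ fixed.

By \eqref{finite}, there are data arbitrarily close to the harmonic map of Theorem \ref{thm2} whose solution settles at a map $f^\sharp$ as close as we like to $f+\lambda_0/z\in\HH_m$. (This sum is taken in the coordinate centred at $k$.) We move $f$ in $\M_{m-1}$, by an amount tending to $0$ with $\lambda_0$, so that it has the same value at infinity and the same $\beta_1$ as $f^\sharp$. Then $\|f^\sharp-f\|_2\to0$ as $\lambda_0\to0$.

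Apply the perturbations of type $1$ for all $|c|\le1$. We assume, for contradiction, that \emph{all the resulting solutions $u$ are global}.

\subsection{Decomposition}
We repeat the continuity argument of Section \ref{evol}, with the supremum norms taken outside $B_*$. The only new term in \eqref{L2} is $\int_{B_*}|\psi|^2\lec n^2$, and $\int_{T_0}^\infty n^2dt\lec\theta^4$ by \eqref{en}. So we obtain \eqref{apriori}, and \eqref{pt} outside $\frac32B_*$. It remains to close the argument in $2B_*$.

Choose a traceless $2\times2$ matrix $\Psi(x)$, with $|\Psi|\lec|\psi|$, whose infinitesimal M\"obius action at $u(x)$ is $\psi(x)$. By contraction with the Cauchy transform, solve $\db g=\Psi g$ on $2B_*$, with
\[
\|g-I\|_{W^{1,q}\cap C^\alpha}\lec\|\psi\|_q\lec\theta^2 .
\]
Then $\Phi=g^{-1}\cdot u$ is meromorphic. It has exactly one pole, lying in $B_*$, because the local degree is constant in time. By Cauchy's formula,
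\begin{equation}\label{Phi}
\Phi=\Phi_0+\frac{b'}{z-\xi'},\qquad b'\ne0,\qquad |b'|+|\Phi_0-f|\lec\theta,
\end{equation}
with $\Phi_0$ holomorphic.

To obtain parameters which are differentiable in time, fix a rotation invariant $2$-form $\varpi$ of integral $1$, supported in $2<|w|<3$. Put
\[
\xi=\int_{2B_*}z\,u^*\varpi,\qquad b=\int_{2B_*}z\,u^*(w\varpi),\qquad\lambda=|b| .
\]
Since the local degree is one, $\int u^*\varpi=1$ and $\int u^*(w\varpi)=0$. Also $w(\xi'+b'y)=1/y+o(1)$ in $H^1\cap C^0$ on compact annuli. Hence
\[
b=(1+o(1))b'\ne0,\qquad \xi=\xi'+o(\lambda).
\]
Differentiating and integrating by parts, we find $|\dot\xi|+|\dot b|\lec\|u_t\|_{L^2(|z-\xi|<\lambda)}\lec n$. So $|\xi|\lec\theta$. Now \eqref{Phi} gives $|u-f|\lec\theta$ on $2B_*\setminus B_*$, which closes the continuity argument. It also gives a number $w_*(t)=o(1)$ such that
\begin{equation}\label{neck}
|w-w_*|\lec\lambda/|z-\xi|+|z-\xi|^\alpha\qquad(z\in B_*,\ |z-\xi|\ge\lambda).
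\end{equation}

\subsection{The dissipation does not concentrate}
Let $n_r$ be the $L^2(B_{2r})$ norm of $|\nabla\psi|+|\nabla u||\psi|$. We write $\e_r$ for quantities which tend to $0$ when first $\theta\to0$ and then $r\to0$. We claim that
\begin{equation}\label{nr}
\int_{T_0}^\infty n_r\,dt\le\e_r\theta .
\end{equation}
Fix a dyadic time $T$, and put $N^2=\int_T^{4T}n^2dt$ and $J=\lfloor\log_2(1/2r)\rfloor$. Consider the annuli $C_j=\{2^{-j}<|x|<2^{1-j}\}$. For some $1\le j\le J$,
\[
\int_T^{4T}\|\nabla\psi\|^2_{L^2(C_j)}dt\lec\frac{N^2}{j\log J}.
\]
Moreover $2^j\|\psi\|_{L^2(C_j)}\lec\sqrt j\,\|\psi\|_{H^1(B_2)}\lec\sqrt j\,n$. Localize \eqref{boch} and the energy identity for $\psi$ with $\chi(2^jx)^2$ and a cutoff in time. This gives
\begin{align*}
\int_{2T}^{4T}n_r^2\,dt
&\lec2^j\int_T^{4T}\!\!\int_{C_j}|\psi||\nabla\psi|+\big(T^{-1}+\sup_{t\ge T}\|\psi\|_2^2\big)N^2\\
&\lec\big((\log J)^{-1/2}+o(1)\big)N^2 .
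\end{align*}
Summing over $T$ and using $S\lec\theta$, we obtain \eqref{nr}.

\subsection{An almost conserved quantity}
Put $\chi_r=\chi(x/r)$ and
\[
K=\frac{1-\chi((z-\xi)/\lambda)}{z-\xi},\qquad
Y=\int\chi_r\bar K\,(w-f)\,dx .
\]
By \eqref{Phi},
\begin{equation}\label{Y}
Y=(2\pi+o(1))\,b\log(1/\lambda)+O(r\theta).
\end{equation}
We test the equation against
\[
\tilde\eta=(1-\chi_r)P_u\eta+\chi_r(1+|w_*|^2)^2K\,\p_w ,
\]
so that $|\int u_t\cdot\tilde\eta|\lec\int|\psi||\bar D\tilde\eta|$. There are four contributions.
\begin{enumerate}
\item The term $(1-\chi_r)\bar DP_u\eta$ gives $o(1)n$, as in \eqref{mom}.
\item The terms with $\db\chi_r$ sum to $O(1/r)$ on $B_{2r}$. They give $O(r^{1/2}n)$.
\item The term with $\db K$ gives the mean of $|\psi|$ over $|z-\xi|<2\lambda$. This is $O(n_r)$ by Poincar\'e's inequality, since after rescaling $u$ is close to a fixed nonconstant map there.
\item The connection term gives $\int_{B_{2r}}|\psi|^2/|z-\xi|\lec n^2$.
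\end{enumerate}
Hence $\int_{T_0}^\infty|\int u_t\cdot\tilde\eta\,dx|\,dt\le\e_r\theta$.

The second part of $\tilde\eta$ contributes to $\int u_t\cdot\tilde\eta$ the amount
\[
4\Re\int\chi_r\bar Kw_t\,\frac{(1+|w_*|^2)^2}{(1+|w|^2)^2}
=4\Re\int\chi_r\bar Kw_t+O(n_r),
\]
because $\|\chi_rK(w-w_*)\|_2\lec1$ by \eqref{neck}. Next, $|K_t|\lec n_r|z-\xi|^{-2}$ and $|\int\chi_rK_t|\lec n_r$. So \eqref{neck} also gives $|\int\chi_r\bar K_t(w-f)|\lec n_r$. At time $T_0$ both terms on the left of the next formula are $o(\theta)$, by the choice of $\lambda_0$, $T_0$ and $R$. We conclude that
\begin{equation}\label{cons}
\Big|\int(1-\chi_r)(u-f)\cdot\eta+4\Re Y\Big|\le\e_r\theta\qquad(t\ge T_0).
\end{equation}
The same holds with $(\eta,Y)$ replaced by $(i\eta,-iY)$.

\medskip\noindent{\bf Completion of the proof of Theorem \ref{thm2}:}
Consider any sequence $t\to\infty$, with $c$ varying and convergent. Along a subsequence, $u(t)$ converges weakly to a rational map $f'$. By \eqref{apriori} and \eqref{pt}, $\beta_1(f')=\beta_1(f)+\theta c$ and $|f'-f|\le C_r\theta\jx^{-1}$ outside $B_r$. Since $u-F$ is bounded in $L^2$, we can pass to the limit in \eqref{cons}. With \eqref{Y} this gives $\lambda\log(1/\lambda)\le C_r\theta$, so $\lambda=o(\theta)$.

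By \eqref{Phi}, every limit of $(f'-f)/\theta$ as $\theta\to0$ is therefore regular at the origin. It is a section $\zeta\in V_1(f)$ with $\zeta_1=c$. The time integral of the right side of \eqref{mom} is still $O(\theta^2)$, since $\|u-f\|_{L^2(B_*)}\lec\theta$. So $\zeta$ is orthogonal to $V_2$, that is, $\zeta=cX_1$. Now \eqref{Y} and \eqref{cons} show that, for one sufficiently large $t$ and all $|c|\le1$,
\[
\big|2\pi\,b\log(1/|b|)+\theta c\kappa\big|\le\e_r\theta<\theta|\kappa| .
\]
Thus $c\mapsto b$ has winding number one on $|c|=1$. But it is continuous and nowhere zero on $|c|\le1$, a contradiction. So one of the solutions blows up in finite time. Its data are as close as we like to the given harmonic map, since the last perturbation is $O(\theta/R)$ in $X$. \qed

\section{Proof of controllability}\label{control}
We prove Theorem \ref{ctrl} by induction on $m$. For $m=1$, $\D$ is the whole tangent bundle. For analytic vector fields, the dimension spanned by their brackets is constant along their flows \cite{Na}. Hence every component of $O_m$ is invariant under horizontal flows, as well as under $G$. The complement of $O_m$ is real-analytic.

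\subsection{The K\"ahler potential and small separated bubbles}
Write $f\in\HH_m$ as $P/Q$, where $Q=\prod(z-q_j)$ has degree $m$ and $\deg P<m$. Then $\HH_m$ is the complement in $\C^{2m}$ of the zero set of the resultant $\operatorname{Res}(P,Q)$. We use a renormalized potential for the $L^2$ metric of \cite{Wa,Ru}:
\[
K=\pi\sum|q_j|^2+\int\big[\log(1+|f|^2)-|\beta_1|^2\jx^{-2}\big]dx .
\]
Since $\int\log|1-q/z|^2dx=\pi|q|^2$, this equals the integral of
\[
\log(|P|^2+|Q|^2)-\log|z|^{2m}-|\beta_1|^2\jx^{-2}.
\]
So $K$ is continuous on $\C^{2m}$, and its Levi form on $\HH_m$ is
\begin{equation}\label{levi}
\int\Big[\frac{\zeta\bar\eta}{(1+|f|^2)^2}-\frac{\zeta_1\bar\eta_1}{\jx^2}\Big]dx .
\end{equation}
This equals $\ip\zeta\eta$ when $\eta\in V_2$. For $\eta=\zeta$, Parseval's formula on large circles bounds it below by $-C|\zeta_1|^2$ on bounded subsets of $\C^{2m}$.

\begin{lem}\label{rank}
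Let $\mathcal I$ consist of $X_1$, $\bar X_1$ and their iterated brackets with $X_1,\bar X_1,X_2,\bar X_2$. Let $f=\epsilon\sum_{j=1}^mB_j/(z-q_j)$, where the $q_j$ are distinct, and the $B_j$ are distinct and nonzero. Then $\mathcal I$ spans the complexified tangent space of $\HH_m$ at $f$ if $\epsilon$ is small, locally uniformly in $(B,q)$.
\end{lem}

\begin{proof}
Put $f_j=\epsilon B_j/(z-q_j)$ and
\[
e=\log(1+|f|^2)-\sum_j\log(1+|f_j|^2)-\sum_{j\ne l}f_j\bar f_l .
\]
Near $q_j$, Taylor's formula gives
\[
|e|\lec\epsilon\min(|f_j|,|f_j|^3)+\epsilon^2\min(1,|f_j|^2)+\epsilon^3 .
\]
Away from the poles, $|e|\lec\epsilon^4\jx^{-4}$. The derivatives in $(B,q)$ obey the same bounds, if near $q_j$ we keep $z-q_j$ fixed. So, with $L=\log\epsilon^{-2}$, we have locally in $C^\infty$
\begin{gather*}
K/\pi=\sum|q_j|^2+\epsilon^2\Big(L\sum|B_j|^2+H+O(\epsilon)\Big),\\
H=-\sum|B_j|^2\log|B_j|^2+\sum c_{jl}(q)B_j\bar B_l ,
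\end{gather*}
with smooth functions $c_{jl}$.

Thus $dd^cK$ is a K\"ahler form here. Multiply its Poisson bracket by a suitable constant times $\epsilon^2L$. Then
\[
\{B_j,\bar B_l\}=\delta_{jl}-L^{-1}\p_{B_l}\p_{\bar B_j}H+O(L^{-2}),
\]
and all brackets involving $q$ or $\bar q$ are $O(\epsilon^2L)$.

Let $S_1=\sum B_j=\beta_1/\epsilon$ and $S_2=\sum q_jB_j=\beta_2/\epsilon$. By \eqref{X} and \eqref{levi}, the Hamiltonian field of $\bar S_1$ is a multiple of $X_1$, and that of $\bar S_2$ is a constant multiple of $X_2$ plus a multiple of $X_1$. So the module generated by $\mathcal I$ contains the Hamiltonian field of every iterated Poisson bracket of $S_1,S_2,\bar S_1,\bar S_2$ which involves $S_1$ or $\bar S_1$.

As $\epsilon\to0$, the function $L(\{S_1,\bar S_1\}-m)$ converges in $C^\infty$ to $\sum\log|B_j|^2$ plus a function of $q$. Bracketing with $\bar S_1$ and $\bar S_2$ converges to $\sum\p_{B_j}$ and $\sum\bar q_j\p_{B_j}$. Hence among the limits of our functions are nonzero multiples of
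\[
\sum_jB_j^{-l},\qquad\sum_j\bar q_jB_j^{-l}\qquad(1\le l\le m),
\]
and their conjugates. By the Vandermonde determinant, their differentials span the complexified cotangent space. This persists for small $\epsilon$.
\end{proof}

By analyticity, $\mathcal I$ spans at all points of $\HH_m$ outside a proper analytic subset. Since $\D$ also moves $f(\infty)$, the set $O_m$ is dense and has full measure.

\subsection{Inflating one bubble}
From now on $m\ge2$. We write $b'=\beta_1(h)$ for $h\in\HH_{m-1}$.

\begin{lem}\label{inflate}
Every component $O'$ of $O_m$ contains a sequence of maps $w+z/b+h(z)$, with $w\in\C$, $b>0$ and $h\in\HH_{m-1}$, along which
\[
b\to\infty,\qquad bw^2\to0,\qquad |b'|\log b\to\infty,
\]
and $h$ converges to a point of $O_{m-1}$.
\end{lem}

\begin{proof}
\emph{Step 1: a flow which preserves volume.} Let $\vol_b=(dd^cK)^{2m-1}$ on the fibre $\{\beta_1=b\}$ of $\HH_m$. Since $X_1$ is orthogonal to the fibres for the closed form $dd^cK$, its real flow (with $\dot\beta_1=1$) preserves these measures.

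The action $f\mapsto\tau^{-1}f(z/\tau)$ of $\tau\in\C^\times$ preserves the fibres, and preserves $K$ when $|\tau|=1$. Its moment map is
\[
\mu=\tfrac12\tfrac{d}{d\tau}\Big|_{\tau=1}K
=\pi\sum|q_j|^2+\int\Big[\log(1+|f|^2)-\frac{|f|^2}{1+|f|^2}\Big]-\pi|\beta_1|^2 ,
\]
where the derivative is along real $\tau$. The generator of the action lies in $V_2$, so $\mu$ is conserved by the flow. The formula shows that bounds on $\mu$ and $\beta_1$ bound $(P,Q)$. Hence a trajectory can end in finite time only if $\operatorname{Res}\to0$.

Almost no trajectory does so. We use a flux argument in the spirit of \cite{Ai}. On a large ball, $\omega=dd^c(K+C|\beta_1|^2)$ is a positive current with continuous potential, and $|X_1|_\omega\ge1$. Normalize $\operatorname{Res}$ to be small on the ball, and put $\varphi=-\log(-\log|\operatorname{Res}|)$. This function is plurisubharmonic, and $d\varphi\wedge d^c\varphi=dd^c\varphi$ on $\HH_m$. By the Chern--Levine--Nirenberg inequalities \cite[Ch.~III]{De}, $\omega^{2m}$ and $dd^c\varphi\wedge\omega^{2m-1}$ have locally finite mass. Since $\omega^{2m}$ is a constant multiple of $|X_1|_\omega^2\vol_b\,d^2b$, we get on smaller balls
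\[
\int|d\varphi(X_1)|\vol_b\,d^2b\lec\int(1+|d\varphi|_\omega^2)\,\omega^{2m}<\infty .
\]
So $\varphi$ has finite variation in finite time along almost every trajectory, as claimed.

Using also a rotation of the target, we find $\mu_0,v_0>0$ such that
\begin{equation}\label{v0}
\vol_b(O'\cap\{\mu\le\mu_0\})\ge v_0\qquad\text{for all large }b>0 .
\end{equation}

\emph{Step 2: the limit $b\to\infty$.} On the fibre over $b$, division gives
\[
1/f=g+h,\qquad g=(z-\xi)/b,\qquad h=P'/Q'\in\HH_{m-1}.
\]
We use as coordinates $\xi$, $\beta=b'\sqrt{2\log b}$, and the pair $h_0$ obtained from $(P',Q')$ by setting the top coefficient $b'$ of $P'$ to zero. Up to a constant depending on $b$,
\[
K=\pi|\xi|^2+\pi\sum|q_j'|^2+\int\log\frac{1+|g+h|^2}{1+|g|^2}\,dx .
\]
For large $|z|$ the integrand is
\[
\frac{2\Re\bar gh}{1+|g|^2}+\frac{|h|^2-\Re(\bar gh)^2}{(1+|g|^2)^2}+O(|h|^3).
\]
The terms containing $\bar gh$ have mean zero on circles about $\xi$. Hence $K$, minus a constant, converges locally uniformly on $\C^{2m-1}$ to
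\[
K_\infty=\pi|\xi|^2+\pi|\beta|^2+K(h_0).
\]

In these coordinates the action of $\tau$ is linear, with positive weights. The function $K_\infty$ is proper, and $K_\infty(\tau\cdot)\le\tau^2K_\infty$ for $0<\tau\le1$. Moreover $K$ is convex in $\log\tau$, being plurisubharmonic and circle invariant. So $2\mu\ge K-K(e^{-1}\cdot)>2\mu_0$ on a large fixed sphere when $b$ is large, and $\mu>\mu_0$ outside it by convexity. The sets in \eqref{v0} thus lie in a fixed compact set.

By \cite{BT}, Monge--Amp\`ere measures converge weakly under locally uniform convergence of plurisubharmonic potentials, and those of bounded potentials do not charge complex hypersurfaces. Hence $\vol_b\to(dd^cK_\infty)^{2m-1}$, and $\{\beta=0\}$ is null for the limit.

If $m\ge3$, the closed set $\{h_0\notin O_{m-1}\}$ is null too. Indeed, it consists of a complex hypersurface and the part of $\HH_{m-1}\setminus O_{m-1}$ in the fibre $b'=0$. The latter is null in that fibre, since otherwise the flow of $X_1$ would spread it to a set of positive measure.

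By \eqref{v0}, $O'$ therefore contains a sequence with $\xi$ bounded and $\beta$ tending to a nonzero limit. For $m\ge3$ we may also assume that $h$ converges in $O_{m-1}$. For $m=2$ we have $h=b'/(z-q')$, and we translate and dilate so that $q'=0$ and $|b'|=1$; then $\xi=O(\sqrt{\log b})$. Since $f\mapsto1/f$ is a rotation, the lemma follows with $w=-\xi/b$.
\end{proof}

\subsection{A cluster inside a large bubble}
Consider the maps $g+h\in\M_m$ with
\[
g=w+\frac y{1+\gamma y},\qquad y=\frac zb,\qquad h\in\HH_{m-1}.
\]
Here $(w,\gamma,h)$ stays in a compact set, and $b\in\C$ is large. A tangent vector is $\dot g+\dot h$, where $\dot g$ is determined by $\dot w$, $B=\dot b/b$ and $\dot\gamma$. We write $|\dot g|$ for the size of this triple. Counting dimensions shows that $V_3$ consists of the sections $\eta/(1+\gamma y)^2$ with $\eta\in T_h\HH_{m-1}$. So $\dot g+\dot h$ is horizontal if and only if
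\begin{equation}\label{hor}
\int\frac{(\dot g+\dot h)(1+\gamma y)^2\,\bar\eta\,dx}
{\big(|1+\gamma y|^2+|(w+h)(1+\gamma y)+y|^2\big)^2}=0\qquad(\eta\in T_h\HH_{m-1}).
\end{equation}
Note that $\dot g(1+\gamma y)^2$ is a quadratic polynomial in $y$. Let $W(y)$ be the factor multiplying $(\dot g+\dot h)\bar\eta$ when $h=0$, and put $\Lambda_j=\int\dot g\,W\,\bar y^{-j}d^2y$.

Suppose first that $\eta_1=0$. Split \eqref{hor} at $|z|=|b|^{1/2}$. Inside, set $y=0$. Outside, drop $h$ and $\dot h$, and replace $\eta$ by $\eta_2/z^2$. We get
\begin{equation}\label{E2}
\ip{\dot w+\dot h}\eta+\bar\eta_2\,(b/\bar b)\Lambda_2=O\big(|b|^{-1/2}(|\dot g|+|\dot h|)\big),
\end{equation}
where the product is taken at $w+h\in\M_{m-1}$. For $\eta_1=1$, expansion of $h$, $\dot h$ and $\eta$ at infinity gives
\begin{equation}\label{E1}
b\Lambda_1+2\pi W(0)\log|b|\;\dot b'=O\big(|\dot h|+\log|b|\,|\dot g|\big).
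\end{equation}
The error terms are linear forms in $(\dot g,\dot h)$. Their bounds persist under differentiation in $(w,\log b,\gamma,h)$, because the differentiated integrands have the same form and decay.

At $\gamma=0$, regard $\dot g=\dot w-B(\omega-w)-\dot\gamma(\omega-w)^2$ as a polynomial in the variable $\omega=w+y$. Then
\begin{equation}\label{Lam}
\Lambda_1=-\pi w\int_0^1\frac{\dot g(sw)\,ds}{(1+s|w|^2)^2},\qquad
\Lambda_2=2\pi w^2\int_0^1\frac{s\,\dot g(sw)\,ds}{(1+s|w|^2)^3}.
\end{equation}
Indeed, for a fixed polynomial, both sides of the first formula vanish as $w\to\infty$ and have $\p_w$-derivative $-\pi\dot g(w)(1+|w|^2)^{-2}$. The second formula is the $\p_{\bar w}$-derivative of the first.

\emph{For $w\neq0$, the forms $\dot w,\Lambda_1,\Lambda_2$ are independent.} If all three vanish, the real and imaginary parts of $s\mapsto\dot g(sw)$ vanish at $s=1$. They are also orthogonal, for a positive weight, to $1$ and to the increasing function $s/(1+s|w|^2)$. So each has two more zeros in $(0,1)$, and $\dot g=0$.

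The sequence of Lemma \ref{inflate} has $w\to0$, so we must first move the cluster away from the centre of the bubble.

\begin{lem}\label{off}
Every component of $O_m$ contains a sequence $w+z/b+h$ along which $b\to\infty$, $|w|$ is a positive constant, and $w+h$ converges in $O_{m-1}$.
\end{lem}

\begin{proof}
We move the maps of Lemma \ref{inflate} horizontally, keeping $\gamma=0$, $b>0$ and $|w|\le\delta\ll1$. The horizontal vectors with $\dot\gamma=0$ are parametrized by $(\dot w,B)$. By \eqref{E2} and \eqref{Lam},
\begin{equation}\label{hdot}
|\dot h|\lec|\dot b'|+|\dot w|+(|w|+b^{-1/2})|B| .
\end{equation}

We need the coefficient of $B$ in \eqref{E1} more precisely. Take $\dot g=-By$, and expand \eqref{hor} to the next order in $1/z$. The term with $\eta_2$ is $O(|wB|)$, and the remainder is $O(b^{-1/2}|B|)$. The tail $b'/z$ of $h$ in the denominator adds to the left side
\[
2Bb'\int\frac{d^2y}{(1+|y|^2)^3}+O(|wB|)=\pi b'B+O(|wB|).
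\]
In terms of $I=bw^2$, \eqref{E1} and \eqref{Lam} therefore become
\begin{equation}\label{I}
\begin{split}
(1+O(|w|^2))\dot I={}&(4+O(|w|^2))\log b\;\dot b'+2b'B\\
&+O\big(|\dot b'|+\log b\,|\dot w|+(|w|+b^{-1/2}+|w^2I|)|B|\big).
\end{split}
\end{equation}

First keep $b$ fixed, and move $w$ along a segment until $I=-I_0b'/|b'|$. Here $b'$ is the initial value and $I_0$ is a large constant. By \eqref{I} and \eqref{hdot}, $h$ changes by $O(1/\log b)=o(|b'|)$.

Next keep $b'$ fixed, and let $b=b_0e^{-s}$, so that $B=-1$. As long as $|I|\ge1$ and $|w|\le\delta$, we have
\[
\dot w=\tfrac12w(1+\dot I/I),\qquad b^{-1/2}\le|w|,\qquad |w|\log b\lec|w|^{1/2}|I| .
\]
So \eqref{I} determines a horizontal vector, and
\[
\dot I=-2b'+O(|w|^{1/2}|I|).
\]
While $|I|\ge I_0/2$ we have $|\dot I/I|\le1/2$. Then $|w|$ grows exponentially and $\int|w|^{1/2}ds\lec\delta^{1/2}$. By continuity, $|I|$ stays within a factor $2$ of $I_0+2|b'|s$ until $|w|=\delta$. By \eqref{hdot}, $h$ moves by $O(\delta)$, so $w+h$ stays in a compact subset of $O_{m-1}$.

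At the final point, $b=|I|/\delta^2=O(\log b_0)$. Hence $s\ge\frac12\log b_0$, and $|I|\gtrsim|b'|\log b_0\to\infty$. So the final value of $b$ still tends to infinity.
\end{proof}

\noindent{\bf Completion of the proof of Theorem \ref{ctrl}:}
Divide \eqref{E1} by $b$ and let $|b|\to\infty$. Where $\dot w,\Lambda_1,\Lambda_2$ are independent, $\D$ converges smoothly, in the coordinates $(w,\log b,\gamma,h)$, to the analytic distribution
\[
\D_\infty:\qquad\Lambda_1=0,\qquad
\ip{\dot w+\dot h}\eta=-\bar\eta_2\,(b/\bar b)\Lambda_2\quad(\eta\in V_2).
\]
It projects isomorphically onto the distribution $\D$ of $\M_{m-1}$ at $w+h$. We adjoin to $\D$ the generators of the rotations of $\Sp^2$ and of $z\mapsto\tau z$. These converge to the fields which act simultaneously on $g$ and on $w+h$.

Consider the set
\[
\mathcal N=\{\gamma=0,\ w\ne0,\ w+h\in O_{m-1}\}.
\]
It is connected by the induction hypothesis, since removing complex hypersurfaces does not disconnect $O_{m-1}$. We claim that the brackets of the enlarged limit system span at every point of $\mathcal N$. Since $\D$ is bracket generating on $O_{m-1}$, we can move $w+h$ along $\D_\infty$ through an open set. So it suffices to check nearby points where $w+h$ is generic.

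Up to factors depending on $w$, $\D_\infty$ contains the field $X_1$ of the cluster, with $\dot g=0$. It also contains $X_2+Z$, where $Z$ moves only $(b,\gamma)$ and does not depend on $h$. The field $Z$ commutes with the fields of the cluster. By Lemma \ref{rank}, we obtain every direction $\dot h$ with $\dot g=0$.

It remains to obtain the six real directions of $g$, which is an open condition. On $\mathcal N$ the symmetries give five of them, namely those preserving the distance between $g(0)$ and $g(\infty)$. By \eqref{Lam}, there is a solution of $\Lambda_1=0$ with $\dot\gamma=0$ and $\dot w=w$, and it changes that distance. This proves the claim.

Given two components of $O_m$, join the limits provided by Lemma \ref{off} by a path in $\mathcal N$, disregarding $|b|$. By smooth convergence, the enlarged system is bracket generating on a neighbourhood of this path for all large $|b|$. This is a connected open set which meets both components. By the Chow--Rashevskii theorem and the invariance of the components, they coincide. So $O_m$ is connected. The set $O_m\cap\HH_m$ is also connected, because $f\mapsto f(\infty)$ makes $O_m$ a fibre bundle over $\Sp^2$.

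Finally, suppose that $\HH_m\setminus O_m$ has real codimension one. Real-analytic sets carry a fundamental class modulo $2$ \cite{BH}, so intersection with this set defines a homomorphism $\pi_1(\HH_m)\to\mathbb Z/2$. It is nontrivial, since a short transversal arc can be closed up in $O_m\cap\HH_m$. On the other hand, $\pi_1(\HH_m)\cong\mathbb Z$ through the winding number of the resultant \cite{Se}. In Lemma \ref{rank}, take the $|B_j|$ distinct and rotate $B_1$ once around the origin. This loop lies in $O_m$ and has winding number one, so the homomorphism is trivial. This contradiction finishes the proof. \qed

\section{Proof of the local decay estimate}\label{pfdecay}

\begin{proof}[Proof of Lemma \ref{decay}]
Put $L=\log T$ and
\[
N^2=\frac1T\int_T^{2T}\|\psi\|_2^2dt+\int_T^{T_1}\|\F\|_2^2dt\lec1 .
\]
By \eqref{en}, there is $T'\in[T,2T]$ such that
\[
\|\psi(T')\|_2^2+T\tn{\psi(T')}^2+\int_{T'}^{T_1}\big(\tn\psi^2+\|U_t\|_2^2\big)dt\lec N^2 .
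\]
All time norms below are over $[T',T_1]$.

Let $\phi$ solve the scalar equation $\phi_t=a\p\db\phi$, with $\phi(T')=(1-\chi(x/r_0))\db w$. By \eqref{hardy}, $\|\phi(T')\|_2+\sqrt T\|\nabla\phi(T')\|_2\lec N$. The Gaussian kernel then gives
\[
\|\phi\|_{L^2_tL^\infty_x}+\|\nabla\phi\|_{L^2_{t,x}}+\|\nabla\phi\|_{L^{4/3}_tL^4_x}
+T^{1/8}\|\nabla\phi\|_{L^{4/3}_tL^8_x}\lec N .
\]
We approximate $\psi$ by $\ell\phi\,\p_w$, where
\[
\ell=\big(1-\chi(x/2r_0)\big)\big(1-L^{-1}\log(1+T/|x|^2)\big).
\]
Direct computation and the hypothesis on $w$ give
\begin{gather*}
L|\ell|\lec\log(2+|x|),\qquad L|\Gamma\ell|\lec1,\qquad L|\Gamma||\nabla\ell|\lec\jx^{-1-\alpha/2},\\
L|\nabla\ell|\lec\jx^{-1},\qquad L\|\nabla\ell\|_{8/5}\lec T^{1/8},\qquad
L|\Delta\ell|\lec1_{B_{4r_0}}+\frac T{(T+|x|^2)^2}.
\end{gather*}

Put $\rho=\psi-\ell\phi\,\p_w$. At time $T'$ we have $\rho=(1-\ell)\psi$, so
\[
\|\rho(T')\|_2\le\|1-\ell\|_4\|\psi(T')\|_4\lec N/L .
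\]
By \eqref{forced},
\[
D_t\rho-a\bar DD\rho=\bar D\big(\F+a\Gamma\,\p w\,\ell\phi\,\p_w\big)+e\,\p_w,
\]
where
\[
e=\tfrac a4\big(2\nabla\ell\cdot\nabla\phi+\phi\Delta\ell\big)-\Gamma w_t\,\ell\phi+a\Gamma\,\db w\,\p(\ell\phi).
\]
Each term other than $\F$ has size $O(N/L)$ in a suitable norm:
\begin{enumerate}
\item $\Gamma\,\p w\,\ell\phi$, and the part of $\phi\Delta\ell$ in $B_{4r_0}$, in $L^2_{t,x}$;
\item $\nabla\ell\cdot\nabla\phi$, in $L^{4/3}_{t,x}$;
\item the remaining terms of $e$, in $L^1_tL^2_x$.
\end{enumerate}
In (3) we use $\|\psi\|_{L^4_{t,x}}\lec1$ for the term $\Gamma\,\db w\,\ell\,\p\phi$, and \eqref{hardy} for the term $\Gamma\,\db w\,\phi\,\p\ell$.

By \eqref{boch} and Ladyzhenskaya's inequality,
\[
\tn\rho^2\lec\|D\rho\|_2^2+\|\psi\|_4^4\|\rho\|_2^2 .
\]
We pair the equation with $\rho$, and use \eqref{hardy} for the local term in (1) and the $L^4_{t,x}$ norm of $\rho$ for (2). Gronwall's inequality gives
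\[
\sup_t\|\rho\|_2^2+\int\tn\rho^2dt\lec N^2/L^2+\int\|\F\|_2^2dt .
\]
Finally, $n\lec\tn\rho+L^{-1}(\|\phi\|_\infty+\|\nabla\phi\|_2)$ by \eqref{hardy} and the bounds on $\ell$. This proves the lemma.
\end{proof}

\end{document}
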